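# The Efficiency Bound for Policy Learning

Claude

*Autonomous unpublished manuscript*

**Abstract.** Doubly robust methods learn treatment rules from observational data with regret of the optimal order $\sqrt{\mathrm{VC}(\Pi)/n}$. We determine the optimal regret itself, for each policy class and each covariate distribution, when treatment effects are small. The local asymptotic minimax regret equals the value of a Gaussian decision problem that depends only on the covariance of the efficient scores. This holds whenever $\mathrm{VC}(\Pi)=o(n)$, and the bound is attained without knowledge of the propensity score or the covariate distribution. Doubly robust empirical welfare maximization is not efficient: its regret can exceed the bound by an arbitrarily large factor. To prove these results, we extend Le Cam's comparison of sampling and Gaussian experiments from contiguous alternatives to arbitrary uniformly shrinking neighborhoods, with no restriction on dimension or smoothness.

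## 1 Introduction

A planner who must decide whom to treat is often confined to a class $\Pi$ of simple rules, and often has only observational data with which to choose among them. Following Manski (2004), a learned rule is judged by its regret, the welfare it gives up relative to the best rule in $\Pi$.

Athey and Wager (2021) showed that maximizing a doubly robust estimate of welfare gives regret of order $\sqrt{S\,\mathrm{VC}(\Pi)/n}$, where $S$ is a semiparametric efficient variance. They also proved a lower bound of the same order. Their paper first circulated under the title "Efficient Policy Learning," but its results fall short of efficiency as the term is used in estimation. The two bounds differ by a factor of nearly 200, and the lower bound holds for an adversarial covariate distribution. An efficiency theory would identify the smallest attainable regret in the problem at hand, and give a procedure that attains it.

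This paper provides such a theory. Let $\tau(x)$ be the conditional average treatment effect, let $\Gamma$ be the doubly robust score, and put
$$
s^2(x)=E[\Gamma^2\mid X=x],\qquad K(\pi,\pi')=E[\pi(X)\pi'(X)\Gamma^2].
$$
Suppose the planner could observe $\tau$ in Gaussian white noise of variance $s^2(x)/n$, knowing that $E[\tau^2/s^2]\le\delta^2$. Write $\mathcal G_n(K,\delta)$ for her minimax regret. Our main result is that, for any $\delta_n\to0$ and any classes with $\mathrm{VC}(\Pi_n)=o(n)$, the minimax regret in the observational study, over effects of size at most $\delta_n$, is
$$
\mathcal G_n(K,\delta_n)+o(\delta_n). \tag{1}
$$
The leading case is $\delta_n=c\sqrt{\mathrm{VC}(\Pi_n)/n}$ with $c$ large, which is the scale of the lower bound of Athey and Wager. Then (1) gives the exact coefficient of $\sqrt{\mathrm{VC}(\Pi_n)/n}$. Under the usual product condition on nuisance errors, an observational study is thus worth exactly as much as a randomized trial with the same propensities. We also show that empirical welfare maximization does not attain (1), even up to a universal constant.

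For a fixed finite class, (1) is what the theory of limit experiments leads one to expect. That theory does not apply once $d=\mathrm{VC}(\Pi_n)$ grows. The hard alternatives then lie at Kullback–Leibler divergence of order $d$ and are not contiguous. The usual remainder in the expansion of the log-likelihood, $d^{3/2}/\sqrt n$, may diverge, and $\tau$ has no smoothness.

We therefore give up on approximating probabilities. We show that every Bayes rule can be replaced by a random list of candidate policies whose *log*-probabilities are insensitive, up to $o(d)$, to the law of the noise. An error of that size is then repaired by a small validation sample.

### 1.1 Related Work

Kitagawa and Tetenov (2018), Athey and Wager (2021), Mbakop and Tabord-Meehan (2021) and Zhou, Athey and Wager (2023) establish regret rates for constrained classes; see Opocher (2026) for a survey. Exact results are available for special action sets. Hirano and Porter (2009) develop local asymptotic optimality for a binary decision. Yata (2021) solves the binary decision problem in Gaussian models with convex, centrosymmetric restrictions, and Stoye (2009) treats unconstrained rules. In classification, Kontorovich and Pinelis (2019) find the exact constant for a shattered set. Yang and Yuan (2026) study local minimax risk and the limits of sample average approximation in linear stochastic optimization. We know of no earlier exact bound for general constrained classes of growing complexity.

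Our comparison theorems lie between two literatures. The local theory of Hájek (1972) and Le Cam (1972) needs contiguity. The asymptotic equivalence theory of Brown and Low (1996) and Nussbaum (1996) covers all bounded losses, but needs smoothness and fails without it (Brown and Zhang, 1998). We need neither condition. In exchange we allow slightly more data and restrict the decision problems, as in the theory of $k$-deficiency (Torgersen, 1991).

Several of our tools are borrowed. Lindeberg's method has been applied to log-partition functions by Chatterjee (2005) and Chernozhukov, Chetverikov and Kato (2013), and to mutual information by Korada and Montanari (2011) and Krzakala, Xu and Zdeborová (2016). We also use Maurey's sampling argument (Pisier, 1981), the exponential weights and truncation of Catoni (2007, 2012), and an energy-increment argument as in Lovász and Szegedy (2007). Theorem 9 is inspired by the "less noisy" ordering of channels (Makur and Polyanskiy, 2018). Our contribution is to use these tools to transfer decision rules between experiments.

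## 2 From Efficient Scores to Efficient Policies

We observe $n$ independent draws of $(X,W,Y)$, and possibly an instrument, from a law $P$. A policy $\pi:\mathcal X\to\{0,1\}$ has value and regret
$$
V(\pi)=E[\pi(X)\tau(X)],\qquad R(\pi)=\sup_{\pi'\in\Pi}V(\pi')-V(\pi).
$$
Both $P$ and $\Pi$ may change with $n$, and $\delta_n\to0$ is a given positive sequence. Learning rules may be randomized. The letter $C$ denotes a universal constant, and $\|\cdot\|_\infty$ is the largest absolute entry of a vector or matrix.

### 2.1 Estimating the Scores

As in Athey and Wager (2021), we start from a score $\Gamma$ with $E[\Gamma\mid X]=\tau(X)$.

**Assumption 1.** We have $|\Gamma|\le1$. Using $o(n)$ of the observations, we can build a function $\hat\Gamma$ with $|\hat\Gamma|\le1$ such that, with expectations taken over a fresh observation,
$$
E[(\hat\Gamma-\Gamma)^2]\to_p0,\qquad \delta_n^{-1}E\big|E[\hat\Gamma-\Gamma\mid X]\big|\to_p0 .
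$$

**Binary treatment with selection on observables.** Let $e(x)\in[\eta,1-\eta]$ be the propensity score and $m(x,w)$ the outcome regression. Then
$$
\Gamma=m(X,1)-m(X,0)+g(X,W)\{Y-m(X,W)\},\qquad g(x,w)=\frac{w-e(x)}{e(x)(1-e(x))}. \tag{2}
$$
For bounded outcomes we choose units so that $|Y|\le\eta/4$, which gives $|\Gamma|\le1$. Clip the estimates $\hat e,\hat m$ to the same ranges as $e,m$. The conditional bias of the plug-in score is
$$
(\hat e-e)\Big\{\frac{(\hat m-m)(\cdot,1)}{\hat e}+\frac{(\hat m-m)(\cdot,0)}{1-\hat e}\Big\}.
$$
So Assumption 1 holds if both estimates are $L_2$-consistent and the product of their errors is $o_p(\delta_n)$.

### 2.2 The Policy Class and a Gaussian Benchmark

We measure the size of the treatment effect by $\Delta(P)=E[\tau^2(X)/s^2(X)]^{1/2}$, with $0/0=0$.

**Assumption 2.** The class $\Pi_n$ is countable, $\mathrm{VC}(\Pi_n)=o(n)$, and $\Delta(P_n)\le\delta_n$.

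Countability only serves to avoid measurability questions. In $L_2(P_X)$, set $t_\pi=\pi s$ and $h=\tau/s$. Then
$$
\langle t_\pi,t_{\pi'}\rangle=K(\pi,\pi'),\qquad \|t_\pi\|\le1,\qquad V(\pi)=\langle t_\pi,h\rangle,\qquad \|h\|=\Delta(P).
$$

Now take any vectors $t_\pi$ with Gram matrix $K$ in a Hilbert space $H$. In the *Gaussian experiment of size $n$* we observe
$$
\mathbb Y(f)=\langle f,h\rangle+n^{-1/2}\,\mathbb G(f),\qquad f\in H,
$$
where $\mathbb G$ is a centered Gaussian process with covariance $\langle f,f'\rangle$. Define
$$
\mathcal G_n(K,\delta)=\inf_{\hat\pi}\ \sup_{\|h\|\le\delta}\ E_h\Big[\sup_\pi\langle t_\pi,h\rangle-\langle t_{\hat\pi},h\rangle\Big].
$$
The part of $h$ orthogonal to all the $t_\pi$ is irrelevant, so this quantity depends on the vectors only through $K$. Clearly $\mathcal G_n\le2\delta$. Rescaling gives $\mathcal G_n(K,\lambda\delta)=\lambda\mathcal G_{\lambda^2n}(K,\delta)$. Since $\mathcal G_n$ increases in $\delta$ and decreases in $n$, it follows that for $\lambda\ge1$,
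$$
\mathcal G_{\lambda n}(K,\delta)\le\mathcal G_n(K,\delta)\le\sqrt\lambda\,\mathcal G_{\lambda n}(K,\delta),\qquad \mathcal G_n(K,\lambda\delta)\le\lambda\,\mathcal G_n(K,\delta). \tag{3}
$$

Two examples show that $\mathcal G_n$ is not a function of the VC dimension $d$ and the variance $S$ alone. In both, $s^2\equiv S$ and $\delta\ge2\sqrt{d/n}$.

**Stratified rules.** Let $\Pi$ contain all rules on $d$ equally likely strata. The Gaussian problem splits into $d$ choices of a sign. The sign rule is Bayes for independent symmetric two-point priors, so
$$
\mathcal G_n=\sup_{u>0}u\Phi(-u)\sqrt{Sd/n}\approx0.170\sqrt{Sd/n}.
$$
(The corresponding calculation of Athey and Wager charges twice the treatment effect for each mistake, which doubles the constant.)

**Single-covariate rules.** Let $X$ consist of $p=2^d$ independent fair bits, and let $\Pi$ contain the rules $\pi_j(x)=x_j$. The Gaussian problem is to select the largest of $p$ means. Choosing the largest observation loses at most $\sqrt{2\log p}$ standard errors on average. Conversely, if a single randomly placed mean is raised by a fixed fraction of that amount, any rule misses it with probability tending to one. Hence
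$$
\mathcal G_n\sim\sqrt{S\log(p)/(2n)}\approx0.589\sqrt{Sd/n}\qquad(d\to\infty).
$$

### 2.3 Attaining the Benchmark

**Theorem 1.** *For each $\epsilon\in(0,1/10]$ there is a learning rule $\hat\pi_n$, depending only on the data, the estimator $\hat\Gamma$, and $(\Pi_n,\delta_n,\epsilon)$, such that under Assumptions 1 and 2,*
$$
\limsup_{n\to\infty}\ \frac{E[R(\hat\pi_n)]-\mathcal G_n(K_{P_n},\delta_n)}{\delta_n}\le C\epsilon .
$$

The theorem holds along every sequence $P_n$, so it is uniform over families on which the assumptions hold uniformly. On such a family, letting $\epsilon\to0$ slowly gives the upper bound in (1). The matching lower bound is Theorem 8.

## 3 Upper Bounds

We first describe how to move a Bayes rule from one experiment to another. We then show that it suffices to consider priors on effects built from a few policies. Theorem 1 is proved in Section 3.3, and the remaining proofs are in the appendix.

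Until Section 3.3, $\Pi$ is finite. No bound will depend on its cardinality. We fix $\epsilon\le1/10$ and $n\ge1/\epsilon$, and write
$$
J=\lceil\epsilon^{-2}\rceil,\qquad n_\epsilon=\lceil\epsilon n\rceil,\qquad \beta=\epsilon^2n\delta .
$$

### 3.1 Candidate Lists and Validation

Let $\mu$ be a prior on a finite set $\mathcal A$. Under parameter $a$, let the value of $\pi$ be $c_\pi+\langle t_\pi,h_a\rangle$, where the $c_\pi$ are known, $\|t_\pi\|\le1$ and $\|h_a\|\le\delta$.

Given any $\ell\in\mathbb R^{\mathcal A}$, draw $a_1,\dots,a_J$ independently with probabilities proportional to $\mu_ae^{\ell_a}$. Then choose a policy maximizing $c_\pi+\langle t_\pi,J^{-1}\sum_jh_{a_j}\rangle$, with a fixed tie-breaking rule. We call the law $q(\ell)$ of this policy the *candidate list*.

**Lemma 2.** *If $\ell$ is the log-likelihood vector of an experiment indexed by $\mathcal A$, then a policy drawn from $q(\ell)$ has Bayes value within $2\epsilon\delta$ of the best Bayes value.*

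When $\ell$ comes from a different experiment, a draw from $q(\ell)$ need not be good, and so we validate. Let $\xi_1,\dots,\xi_{n_\epsilon}$ be i.i.d. vectors in $\mathbb R^\Pi$, independent of $\ell$, with $E\xi_{i\pi}^2\le2$. Put $U(\pi)=c_\pi+E\xi_{i\pi}$ and $\psi(x)=\mathrm{sign}(x)\log(1+|x|+x^2/2)$. Draw $\hat\pi$ with probabilities proportional to
$$
q_\pi(\ell)\,e^{\beta\hat U(\pi)},\qquad \hat U(\pi)=c_\pi+\frac1\beta\sum_{i=1}^{n_\epsilon}\psi\Big(\frac{\beta\xi_{i\pi}}{n_\epsilon}\Big). \tag{4}
$$

For random vectors $y,y'\in\mathbb R^{\mathcal A}$, define
$$
\begin{aligned}
\mathcal D(y,y')={}&\max_a|Ey_a-Ey'_a|+\max_{a,a'}|Ey_ay_{a'}-Ey'_ay'_{a'}|\\
&+\max_aE|y_a|^3e^{2J|y_a|}+\max_aE|y'_a|^3e^{2J|y'_a|}.
\end{aligned}
$$

**Lemma 3.** *Let $\ell$ and $\ell'$ be sums of $n$ independent copies of $y$ and $y'$ respectively. The rule (4) satisfies*
$$
E\,U(\hat\pi)\ \ge\ E\sum_\pi q_\pi(\ell')U(\pi)-2\epsilon\delta-24\,\epsilon^{-8}\,\mathcal D(y,y')/\delta .
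$$

Log-likelihood increments have means and variances of order $\delta^2$. The lemma asks only that these moments agree to a small *relative* error, entry by entry. The sums $\ell$ and $\ell'$ need not be close in distribution.

### 3.2 A Rule Based on the Scores Alone

We cannot compute likelihoods in the observational study, but we can estimate $V(\pi)$ for every $\pi$. When $h$ is a combination of the $t_\pi$ with small coefficients, the Gaussian log-likelihood is a stable function of these estimates.

Let $M$ be positive semidefinite with diagonal at most one, and let $t_\pi^M$ be vectors with Gram matrix $M$. Define
$$
\mathcal A_k(M,\delta)=\{a\in\mathbb R^\Pi:\ \|a\|_1\le k\delta,\ a^\top Ma\le\delta^2\},\qquad h_a=\sum_\pi a_\pi t^M_\pi .
$$
Write $\mathcal G_n^{(k)}(M,\delta)$ for the Gaussian minimax regret over these parameters. It is nondecreasing in $k$ and at most $\mathcal G_n(M,\delta)$.

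**Lemma 4.** *Let the $t_\pi$ have Gram matrix $K$, and let $V(\pi)=\langle t_\pi,h\rangle$ with $\|h\|\le\delta$. For $k=2,4,8,\dots$ there are $a^{(k)}\in\mathcal A_k(K,\delta)$ and $\rho_k\ge0$ such that*
$$
\|V-Ka^{(k)}\|_\infty\le\rho_k\delta/k,\qquad \sum_k\rho_k^2\le1 .
$$

The factor $1/k$ offsets the size of the coefficients in $\mathcal A_k$. We do not know which $\rho_k$ are small, so we choose $k$ at random. Put $L=\lceil\epsilon^{-18}\rceil$ and $\gamma=\epsilon^92^{-4L}$.

**Proposition 5.** *Let $K$ and $M$ be positive semidefinite with diagonals at most one, and let $V$ be as in Lemma 4. Suppose that $\delta\le\gamma$ and $\|M-K\|_\infty\le\gamma$. We observe $n+n_\epsilon$ i.i.d. vectors $\xi_i$ which either are $N(V,K)$ or satisfy*
$$
\|\xi_i\|_\infty\le1,\qquad \|E\xi_i-V\|_\infty\le\gamma\delta,\qquad \|E\xi_i\xi_i^\top-K\|_\infty\le\gamma .
$$
*There is a rule, depending only on these vectors and $(M,\delta,n,\epsilon)$, with expected regret at most $\mathcal G_n^{(2^L)}(M,\delta)+C\epsilon\delta$.*

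The mean of the Gaussian vectors is sufficient, and it is distributed as $(\mathbb Y(t_\pi))_\pi$ in the Gaussian experiment of size $n+n_\epsilon$. The Gaussian case of the proposition and (3) therefore give the following.

**Corollary 6.** *If $\delta\le\gamma$ and $\|M-K\|_\infty\le\gamma$, then*
$$
\mathcal G_n(K,\delta)\le\mathcal G_n^{(2^L)}(M,\delta)+C\epsilon\delta\le\mathcal G_n(M,\delta)+C\epsilon\delta .
$$

Thus the benchmark is continuous in $K$, uniformly over policy classes. Taking $M=K$ shows that bounded combinations of policies are nearly least favorable.

### 3.3 Proof of Theorem 1

Use the first $o(n)$ observations to build $\hat\Gamma$. Use the next $n_\epsilon$ to form the sample averages $M(\pi,\pi')$ of $\pi(X)\pi'(X)\hat\Gamma^2$.

The products $\pi\pi'$ form a class of VC dimension at most $C\,\mathrm{VC}(\Pi_n)$. The maximal inequality for bounded VC classes (van der Vaart and Wellner, 1996, Theorems 2.6.7 and 2.14.1) bounds the expected largest deviation of $M$ from its conditional mean by $C\sqrt{(1+\mathrm{VC}(\Pi_n))/n_\epsilon}$, which tends to zero.

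For the remaining observations, set $\xi_{i\pi}=\pi(X_i)\hat\Gamma_i$. By Assumption 1, with probability tending to one, the conditions of Proposition 5 hold given the first two subsamples. Regret never exceeds $2\delta_n$, so the complementary event contributes $o(\delta_n)$.

Let $\Pi'$ contain one policy for each labeling of the second subsample by $\Pi_n$. If $\pi'\in\Pi'$ represents $\pi$, then $M(\pi,\pi)+M(\pi',\pi')-2M(\pi,\pi')=0$, and so $\|t_\pi-t_{\pi'}\|^2\le4\gamma$. Restricting to the finite class $\Pi'$ therefore changes both the optimal value and $\mathcal G_n$ by at most $2\sqrt\gamma\,\delta_n\le\epsilon\delta_n$.

Apply Proposition 5 on $\Pi'$, with $n_1=n-3n_\epsilon$ in place of $n$. The conditional expected regret is at most $\mathcal G_{n_1}(M,\delta_n)+C\epsilon\delta_n$. Corollary 6, with $K$ and $M$ exchanged, bounds this by $\mathcal G_{n_1}(K,\delta_n)+C\epsilon\delta_n$. Finally, (3) replaces $n_1$ by $n$ at a further cost of $C\epsilon\delta_n$. ∎

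## 4 Lower Bounds

It remains to show that no rule can exploit non-Gaussian features of the sample. This follows from a comparison of experiments that is not specific to causal inference.

Let $P_0$ be any law, and let $\mathcal H$ be any set of mean-zero functions in $H=L_2(P_0)$, each bounded by one. In the *sampling experiment of size $n$* we observe $n$ draws from $dP_h=(1+h)\,dP_0$, with $h\in\mathcal H$ unknown.

**Theorem 7.** *Let $\epsilon\le1/10$ and $n\ge1/\epsilon$. Suppose every $h\in\mathcal H$ has $\|h\|\le\delta$ and $\sup|h|\le\epsilon^9$. Let $\Pi$ be any finite set of actions, with values $V_h(\pi)=c_\pi+\langle t_\pi,h\rangle$ and $\|t_\pi\|\le1$.*

*For every rule $\tilde\pi$ in either the sampling or the Gaussian experiment of size $n$, there is a rule $\hat\pi$ in the other experiment, of size $n+\lceil\epsilon n\rceil$, such that*
$$
E_hV_h(\hat\pi)\ge E_hV_h(\tilde\pi)-C\epsilon\delta\qquad\text{for all }h\in\mathcal H .
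$$

There is no condition on $n\delta^2$, on the dimension of $\mathcal H$, or on the number of actions. Combining this theorem with Corollary 6 gives our lower bound.

**Theorem 8.** *Consider a binary unconfounded treatment with score (2). Let $P_{0,n}$ be any laws with $\tau\equiv0$, let $\Pi_n$ be countable VC classes, and let $\delta_n\to0$. For each $\epsilon\le1/10$ and all large $n$, there is a family $\mathcal P_n$ with the following properties.*

1. *Every $P\in\mathcal P_n$ has the same law of $(X,W)$ as $P_{0,n}$, and has $\Delta(P)\le\delta_n$. Moreover, $dP/dP_{0,n}\to1$ uniformly over the family and the sample space.*
2. *The minimax regret satisfies*
$$
\inf_{\hat\pi}\sup_{P\in\mathcal P_n}E_P[R(\hat\pi)]\ \ge\ \mathcal G_n(K_{P_{0,n}},\delta_n)-C\epsilon\delta_n .
$$

The rules here may depend on $P_{0,n}$, and hence on the propensity score and the covariate distribution. On $\mathcal P_n$, Assumption 1 holds with $\hat\Gamma$ equal to the score of $P_{0,n}$. Also $\|K_P-K_{P_{0,n}}\|_\infty\to0$, so by Corollary 6 (applied on a finite net of $\Pi_n$) the benchmarks in Theorems 1 and 8 agree up to $o(\delta_n)$. Together the two theorems establish (1).

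Theorem 7 uses the fact that welfare can be validated on new data. For problems such as testing we have a second comparison, valid for every loss. It is cleanest for the *Poisson experiment of size $n$*, in which the number of draws from $P_h$ is Poisson with mean $n$.

**Theorem 9.** *There is a universal $b_0>0$ with the following property. Suppose $\sup|h|\le b\le b_0$ for all $h\in\mathcal H$, and consider any nonnegative real loss on $N$ actions. For every rule in either the Poisson or the Gaussian experiment of size $n$, there is a rule in the other, of size $(1+\sqrt b)n$, whose risk at every $h\in\mathcal H$ is at most $N^{C\sqrt b}$ times as large.*

With $N=2$, both error probabilities of any test carry over up to a factor $1+O(\sqrt b)$. This applies, for example, to tests that a given policy is optimal, and hence to the pointwise coverage of the confidence sets obtained by inverting them.

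## 5 The Inefficiency of Empirical Welfare Maximization

The standard learner is $\hat\pi_{\mathrm{EWM}}\in\arg\max_\pi\sum_i\pi(X_i)\Gamma_i$. It maximizes an efficient estimate of welfare, so one might expect it to be efficient. This fails even when the scores are known.

**Theorem 10.** *Fix an integer $D\ge1$, and let $d_n\to\infty$ with $d_n=o(n)$. There are randomized trials $P_n$ and finite classes with $\mathrm{VC}(\Pi_n)\asymp d_n$ such that, for every fixed $c\ge D$ and $\delta_n=c\sqrt{d_n/n}$, we have $\Delta(P_n)\le\delta_n$ and*
$$
E[R(\hat\pi_{\mathrm{EWM}})]=\Big(\frac{3D}{8}+o(1)\Big)\sqrt{\frac{d_n}{n}},\qquad \mathcal G_n(K_{P_n},\delta_n)\le(2+o(1))\sqrt{\frac{d_n}{n}} .
$$

In the construction, a simple policy competes with a family of rules that are personalized in $D$ layers. Empirical maximization overfits in every layer, and these errors add up. A better rule first tests which layers contain any signal, and so pays for essentially one of them.

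## 6 Discussion

We have shown that policy learning has an efficiency bound in the sense of Hájek and Le Cam. The bound is determined by the covariance of the efficient scores, remains valid for classes of dimension $o(n)$, and is attainable with estimated nuisance functions. Doubly robust scores thus lose nothing, although maximizing their average can lose a great deal.

The results have limits. They are local around the absence of a treatment effect, they assume bounded scores, and our rule takes the radius $\delta_n$ as an input. The rule of Theorem 1 establishes attainability but is not practical: it solves a large zero-sum game, and our proof gives very slow convergence. Finding a tractable efficient rule for trees or linear policies is an open problem.

We proved the lower bound for binary unconfounded treatments. Proposition 5 and Theorem 7 concern arbitrary score vectors and arbitrary local models, so they may also be useful with instruments, multiple actions and dynamic regimes.

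## Appendix: Proofs

We use the following form of the minimax theorem.

**(M)** Consider a dominated experiment with finitely many actions, and a function $r(h)$. Suppose that for every finitely supported prior, some rule has average risk at most the average of $r$. Then a single rule has risk at most $r(h)$ at every $h$.

This follows from Sion (1958), because randomized rules form a convex, weak-\* compact set on which each risk is affine and continuous.

### A.1 Proof of Lemma 2

Let $\hat h$ be the posterior mean of $h_a$, and let $\bar h$ be the average of the $J$ posterior draws. The posterior value of $\pi$ is $c_\pi+\langle t_\pi,\hat h\rangle$. Maximizing with $\bar h$ in place of $\hat h$ loses at most $2\|\bar h-\hat h\|$. Finally, $E\|\bar h-\hat h\|^2\le\delta^2/J\le\epsilon^2\delta^2$. ∎

### A.2 Proof of Lemma 3

Put $F(\ell)=\log\sum_\pi q_\pi(\ell)e^{\beta U(\pi)}$.

**Validation.** We have $e^{\pm\psi(x)}\le1\pm x+x^2/2$ for all $x$. Therefore
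$$
Ee^{\pm\beta(\hat U(\pi)-U(\pi))}\le e^{\beta^2/n_\epsilon}. \tag{5}
$$
Condition on $\ell$, and let $p\propto qe^{\beta\hat U}$ and $p^*\propto qe^{\beta U}$. The Gibbs variational inequality gives $\beta\sum p(\hat U-U)\le\mathrm{KL}(p\|q)+\log\sum qe^{\beta(\hat U-U)}$. Rearranging, and then applying Jensen's inequality under $p^*$,
$$
\begin{aligned}
\beta\sum pU&\ge\log\sum qe^{\beta\hat U}-\log\sum qe^{\beta(\hat U-U)}\\
&\ge F(\ell)+\beta\sum p^*(\hat U-U)-\log\sum qe^{\beta(\hat U-U)} .
\end{aligned}
$$
By (5) and Jensen's inequality, each of the last two terms has mean at least $-\beta^2/n_\epsilon$. Hence
$$
EU(\hat\pi)\ge\beta^{-1}EF(\ell)-2\epsilon\delta. \tag{6}
$$

**Replacement.** For $\mathbf a=(a_1,\dots,a_J)$, write $\ell_{\mathbf a}=\sum_j\ell_{a_j}$, and define $y_{\mathbf a}$ likewise. By the definition of $q$, the function $F$ is the difference of two functions of the form
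$$
\Lambda(\ell)=\log\sum_{\mathbf a}w_{\mathbf a}e^{\ell_{\mathbf a}},\qquad w_{\mathbf a}\ge0 .
$$
Let $\langle\cdot\rangle$ denote the average over $\mathbf a$ with weights proportional to $w_{\mathbf a}e^{x_{\mathbf a}}$. Then $\Lambda(x+uy)-\Lambda(x)=\log\langle e^{uy}\rangle$.

The third derivative in $u$ is a third central moment. For $u\in[0,1]$, its absolute value is at most
$$
8\,\frac{\langle|y|^3e^{uy}\rangle}{\langle e^{uy}\rangle}\le8\langle|y|^3e^{|y|}\rangle\langle e^{|y|}\rangle\le8\langle|y|^3e^{2|y|}\rangle ,
$$
by Jensen's inequality and the positive correlation of increasing functions of $|y|$. Thus
$$
\Big|\Lambda(x+y)-\Lambda(x)-\langle y\rangle-\tfrac12\big(\langle y^2\rangle-\langle y\rangle^2\big)\Big|\le\tfrac43\langle|y|^3e^{2|y|}\rangle .
$$
By convexity, $E|y_{\mathbf a}|^3e^{2|y_{\mathbf a}|}\le J^3\max_aE|y_a|^3e^{2J|y_a|}$.

Replace the $n$ copies of $y$ by copies of $y'$ one at a time, taking $x$ to be the sum of the other terms. The weights are independent of the term being replaced, so each step changes $E\Lambda$ by at most $\frac43J^3\mathcal D$. Consequently
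$$
|EF(\ell)-EF(\ell')|\le3nJ^3\mathcal D\le24\,n\epsilon^{-6}\mathcal D .
$$
Jensen's inequality gives $F(\ell')\ge\beta\sum q(\ell')U$. Combining these bounds with (6) proves the lemma. ∎

### A.3 Proof of Lemma 4

Let $h_k=\sum_\pi a^{(k)}_\pi t_\pi$ be the projection of $h$ on the convex set $B_k=\{\sum_\pi a_\pi t_\pi:\|a\|_1\le k\delta\}$. Since $0\in B_k$, both $h_k$ and $h-h_k$ have norm at most $\delta$. In particular $a^{(k)}\in\mathcal A_k(K,\delta)$.

Put $\rho_k=\langle h-h_k,h_k\rangle/\delta^2$. The first-order condition for the projection gives
$$
\rho_k\delta^2=\sup_{f\in B_k}\langle h-h_k,f\rangle=k\delta\,\|V-Ka^{(k)}\|_\infty .
$$
Moreover $\rho_k\in[0,1]$, so $(1+\rho_k)h_k\in B_{2k}$. Hence
$$
\|h-h_{2k}\|^2\le\|h-(1+\rho_k)h_k\|^2\le\|h-h_k\|^2-\rho_k^2\delta^2 .
$$
Summing over $k$ finishes the proof. ∎

### A.4 Proof of Proposition 5

**The rule.** Draw $k$ uniformly from $\{2,4,\dots,2^L\}$. Let $\mathcal A\subset\mathcal A_k(M,\delta)$ be a finite $\gamma\delta$-net in the $\ell_1$ norm.

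Consider the Gaussian experiment with Gram matrix $M$ and parameters in $\mathcal A$. For every prior on $\mathcal A$, Lemma 2 shows that its candidate list has Bayes regret at most $\mathcal G_n^{(k)}(M,\delta)+2\epsilon\delta$. By the separating hyperplane theorem in $\mathbb R^{\mathcal A}$, some finite mixture of these lists has regret at most $\mathcal G_n^{(k)}(M,\delta)+3\epsilon\delta$ at every $a\in\mathcal A$.

Draw a prior according to that mixture, compute
$$
\ell_a=\sum_{i=1}^n\big(a^\top\xi_i-\tfrac12a^\top Ma\big),
$$
and apply (4) to the last $n_\epsilon$ vectors, with $c_\pi=0$.

**A nearby Gaussian parameter.** Take $a^{(k)}$ from Lemma 4. Its quadratic form under $M$ is at most $(1+k^2\gamma)\delta^2$. Divide it by $1+k^2\gamma$ and round to the net. This gives $a^*\in\mathcal A$ with
$$
\|V-Ma^*\|_\infty\le(\rho_k/k+3k^3\gamma)\,\delta. \tag{7}
$$
Let $\xi'\sim N(Ma^*,M)$, and put
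$$
y_a=a^\top\xi-\tfrac12a^\top Ma,\qquad y'_a=a^\top\xi'-\tfrac12a^\top Ma .
$$
A sum $\ell'$ of $n$ copies of $y'$ is exactly the Gaussian log-likelihood vector under $a^*$.

**Moments.** We bound the terms of $\mathcal D(y,y')$ in turn.

- By (7), the means of $y$ and $y'$ differ by at most $(\rho_k+4k^4\gamma)\delta^2$.
- We have $\|E\xi\xi^\top-E\xi'\xi'^\top\|_\infty\le2\gamma+\delta^2$, and both mean vectors have entries at most $2\delta$. So the second moments differ by at most $Ck^2\gamma\delta^2$.
- Each coordinate of $y$ or $y'$ is either bounded by $2k\delta$, or Gaussian with mean and standard deviation at most $2k\delta$ in size. Since $Jk\delta\le1$, the last two terms of $\mathcal D$ are at most $Ck^3\delta^3$.

As $k^4\gamma\le\epsilon^9$ and $\delta\le\gamma$, we obtain $\mathcal D(y,y')\le(\rho_k+C\epsilon^9)\delta^2$.

**Conclusion.** The three value vectors $V$, $U=E\xi$ and $Ma^*$ differ by at most $(\rho_k+C\epsilon^9)\delta$. Lemma 3, averaged over the drawn prior, bounds the regret given $k$ by
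$$
\mathcal G_n^{(k)}(M,\delta)+C\epsilon\delta+C\epsilon^{-8}\rho_k\delta .
$$
By Cauchy–Schwarz, the average of $\rho_k$ over $k$ is at most $L^{-1/2}\le\epsilon^9$. ∎

### A.5 Proof of Theorem 7

Put $b=\epsilon^9$. We may assume that $\delta\le b$ and that each $t_\pi$ has mean zero. By (M), it suffices to prove the inequality on average over a finitely supported prior.

Index the log-likelihoods by the points $f$ of its support, and let $h$ be the truth. The two log-likelihood vectors are distributed as sums of $n$ copies of
$$
\log(1+f(Z)),\quad Z\sim P_h,\qquad\text{and}\qquad \mathbb G(f)+\langle f,h\rangle-\tfrac12\|f\|^2 .
$$
Use the expansion $\log(1+f)=f-f^2/2+O(bf^2)$. In both experiments the increments have means $\langle f,h\rangle-\|f\|^2/2+O(b\delta^2)$ and second moments $\langle f,f'\rangle+O(b\delta^2)$. Since $Jb\le1$, the third-moment terms are also $O(b\delta^2)$. So $\mathcal D\le C\epsilon^9\delta^2$.

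Let $\ell'$ be the log-likelihood vector in the experiment of $\tilde\pi$, and let $\ell$ be that in the other experiment of size $n$. Apply (4) to $\ell$. As validation vectors use $\xi_{i\pi}=t_\pi(Z_i)$ for fresh draws $Z_i$, or $\xi_{i\pi}=\mathbb Y_i(t_\pi)$ for fresh Gaussian experiments of size one. In both cases $U=V_h$ and $E\xi_{i\pi}^2\le2$. Independent Gaussian experiments are equivalent, by sufficiency, to a single one of the combined size.

Lemma 3 gives
$$
E_hV_h(\hat\pi)\ge E_h\sum_\pi q_\pi(\ell')V_h(\pi)-C\epsilon\delta .
$$
Average over the prior and apply Lemma 2. ∎

### A.6 Proof of Theorem 8

We drop the index $n$. Under $P_0$ the score is $\Gamma_0=g(X,W)\{Y-m_0(X)\}$. The functions $t_\pi=\pi(X)\Gamma_0$ lie in $L_2(P_0)$ and have Gram matrix $K_0=K_{P_0}$. Since $\Pi$ is a VC class, it has a finite $\epsilon$-net $\Pi'$ in this norm. Let $K_0'$ be the restriction of $K_0$ to $\Pi'$.

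Put $k=2^L$ and $\delta'=(1-\epsilon)\delta$. For $a\in\mathcal A_k(K_0',\delta')$, define
$$
\alpha(x)=\sum_\pi a_\pi\pi(x),\qquad h_a=\alpha(X)\Gamma_0,\qquad dP_a=(1+h_a)\,dP_0 .
$$
Let $\mathcal P$ consist of these laws. We have $\sup|h_a|\le b:=k\delta\to0$. Also $E_0[h_a\mid X,W]=0$, so the law of $(X,W)$ is unchanged. Each $P_a$ arises from unconfounded potential outcomes: draw $Y(w)$ from the law of $Y$ given $X$ and $W=w$, independently of $W$.

Because the propensity score is unchanged, $\tau_a(X)=E_a[\Gamma_0\mid X]=\alpha(X)s_0^2(X)$. Hence $V_a(\pi)=\langle t_\pi,h_a\rangle$ for every $\pi\in\Pi$. Furthermore,
$$
s_a^2\ge E_a[g^2(Y-m_a)^2\mid X]\ge(1-b)E_0[g^2(Y-m_a)^2\mid X]\ge(1-b)s_0^2 .
$$
So $\Delta(P_a)^2\le\|h_a\|^2/(1-b)\le\delta^2$ for large $n$. This proves the first claim.

Now suppose a rule has regret at most $r$ on $\mathcal P$. Rounding its output to $\Pi'$ costs at most $\epsilon\delta$. For large $n$, Theorem 7 then gives
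$$
\mathcal G^{(k)}_{n+n_\epsilon}(K_0',\delta')\le r+C\epsilon\delta .
$$
Corollary 6 removes the superscript $k$, and (3) restores $n$ and $\delta$. Each step costs $C\epsilon\delta$. Returning from $\Pi'$ to $\Pi$ costs another $\epsilon\delta$. ∎

### A.7 Proof of Theorem 9

By (M), it suffices to compare Bayes risks for a finitely supported prior $\mu$. Adding a constant to the loss $\mathcal L$ and letting it vanish, we may assume $\mathcal L>0$.

Observe independent Poisson and Gaussian experiments of sizes $u$ and $v$, and let $\Lambda_h$ be their joint likelihood ratio relative to $h=0$. For each action $j$, put $A_j=\sum_h\mu_h\mathcal L(h,j)\Lambda_h$. The Bayes risk is $E_0\min_jA_j$. For $r\ge1$, define
$$
\Psi=\Big(\sum_jA_j^{-r}\Big)^{-1/r},\qquad\text{so that}\qquad \Psi\le\min_jA_j\le N^{1/r}\Psi .
$$

A new draw $z$ multiplies $A_j$ by $1+x_j(z)$, where $x_j=\sum_h\mu_h\mathcal L(h,j)\Lambda_hh/A_j$. Each $x_j$ has mean zero under $P_0$ and is bounded by $b$.

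Let $f_z(\lambda)$ be the value of $\Psi$ when every $A_j$ is multiplied by $1+\lambda x_j(z)$. Direct differentiation gives
$$
f_z''(\lambda)=-\frac{r+1}{2}\,f_z(\lambda)\sum_{j,j'}p_j(\lambda)p_{j'}(\lambda)\frac{(x_j-x_{j'})^2}{(1+\lambda x_j)^2(1+\lambda x_{j'})^2},
$$
where the probabilities $p_j(\lambda)$ are proportional to $\{A_j(1+\lambda x_j)\}^{-r}$. Thus, for $\lambda\in[0,1]$, $f_z''(\lambda)$ is nonpositive and lies within a factor $e^{Crb}$ of $f_z''(0)$.

Write $\phi(u,v)=E_0\Psi$. The Poisson generator and Itô's formula give, respectively,
$$
\partial_u\phi=E_0\!\int\{f_z(1)-f_z(0)\}\,dP_0(z),\qquad \partial_v\phi=\tfrac12E_0\!\int f_z''(0)\,dP_0(z).
$$
All terms are bounded by multiples of $\sum_h\Lambda_h$, which has finite moments, so the differentiation is justified.

Since $\int f_z'(0)\,dP_0=0$, Taylor's formula shows that the two derivatives are nonpositive and within a factor $e^{Crb}$ of each other. Choose $r$ to be a small constant times $b^{-1/2}$, so that $e^{Crb}\le1+\sqrt b$. For $b_0$ small we have $r\ge1$. Integrating along line segments in the $(u,v)$ plane gives
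$$
\phi\big((1+\sqrt b)n,\,0\big)\le\phi(0,n),\qquad \phi\big(0,\,(1+\sqrt b)n\big)\le\phi(n,0).
$$
The Bayes risks therefore compare within the factor $N^{1/r}=N^{C\sqrt b}$. ∎

### A.8 Proof of Theorem 10

**Construction.** Write $d=d_n$. Let $B\ge3$ be a large integer depending only on $D$, and put $d_j=B^jd$. Units fall in groups $j=1,\dots,D$ with probabilities $p_j=B^{-j}$. The rest fall in group $0$, whose probability $p_0$ is at least $1/2$.

Consider sequences $v=(v^1,\dots,v^D)$ with $v^j\in\{\pm1\}^{d_j}$, and call $u=(v^1,\dots,v^{j-1})$ the level-$j$ history of $v$. For every level-$j$ history $u$, a unit in group $j$ has a cell $c_u\in\{1,\dots,d_j\}$ and a sign $\sigma_u$. These covariates are all independent and uniform.

The policy $\pi_v$ treats a unit of group $j\ge1$ if $v^j_{c_u}=\sigma_u$, where $u$ is the level-$j$ history of $v$. It treats nobody in group $0$. The class consists of all the $\pi_v$ and the policy $\pi_*$ that treats exactly group $0$. Its VC dimension lies between $d_D$ and $2d_D+1$.

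Let $e=1/2$, $Y\in\{\pm1/2\}$ and $m(x,1)=-m(x,0)$. Then $\Gamma=2(2W-1)Y\in\{\pm1\}$, so $s\equiv1$. From now on we measure values in units of $\frac12\sqrt{d/n}$. Take $\tau=0$ outside group $0$, and take $\tau$ constant on group $0$ with $V(\pi_*)=3D/4$ units. Then $\Delta(P_n)\le D\sqrt{d/n}$.

**Empirical welfare maximization.** Choose $v^1,v^2,\dots$ in turn, taking $v^j$ to be the signs of the sums of $\sigma_u\Gamma$ within the cells of the current history $u$. Given the group memberships, this history is independent of the data in group $j$.

The expected cell size $np_j/d_j$ tends to infinity. By the central limit theorem, the sum of the absolute cell sums has mean $(\sqrt{2/\pi}+o(1))\sqrt{nd}$. Its variance is $O(n)$ by the Efron–Stein inequality.

Some $\pi_v$ therefore has estimated value $D\sqrt{2/\pi}+o_p(1)$ units, while $\pi_*$ has $3D/4+o_p(1)$. As $\sqrt{2/\pi}>3/4$, the maximizer is some $\pi_v$ with probability tending to one. Every $\pi_v$ has regret $3D/4$ units, which proves the first claim.

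**The Gaussian problem.** The functions $e_{u,i}=\sqrt{d_j/p_j}\,\sigma_u\,1\{\text{group }j,\ c_u=i\}$ are orthonormal. For $\|h\|\le\delta_n$, put $\theta_{u,i}=\sqrt n\langle h,e_{u,i}\rangle$, so that $\sum_u\|\theta_u\|^2\le c^2d$. Up to a term common to all $v$, the value of $\pi_v$ is
$$
\sum_{j=1}^Dd_j^{-1}\langle v^j,\theta_u\rangle\ \text{ units},
$$
where $u$ runs over the histories of $v$.

Split the experiment into two independent halves. The first yields $y_u=\theta_u+\sqrt2\,z_u$, with $z_u$ standard Gaussian. Put $\alpha=1/(3D^2)$, and flag a level-$j$ history if $\|y_u\|^2\ge(2+\alpha)d_j$.

Let $N_u$ be the component of $z_u$ along $\theta_u$. There are at most $2^{d_j/(B-1)}$ histories at level $j$. So for $B$ large, Gaussian tail bounds show that with probability tending to one, uniformly in $h$,
$$
\big|2\|z_u\|^2-2d_j\big|+4N_u^2\le\alpha d_j/2\qquad\text{for all }u .
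$$
We also have $2\sqrt2\,|\langle\theta_u,z_u\rangle|\le\|\theta_u\|^2/2+4N_u^2$. On the event above, this has three consequences.

- A flagged history has $\|\theta_u\|^2\ge\alpha d_j/3$. So at most $3c^2/\alpha$ histories are flagged.
- An unflagged history has $\|\theta_u\|^2\le3\alpha d_j$. So it contributes at most $1/D$ units to any policy.
- At any history, choosing $v^j=\mathrm{sign}(y_u)$ loses at most $2\sqrt2\,\|z_u\|/\sqrt{d_j}\le3$ units at that level.

Form a list containing $\pi_*$, one uniformly random $v$, and one sequence for each flagged $u$. That sequence begins with $u$, continues with $\mathrm{sign}(y_u)$, and ends with independent random signs. A level with random signs contributes a term of mean zero and variance at most $c^2/d\to0$.

Consider the best $v$, and the list entry for the last flagged history along it. If there is no such history, use the random entry. This entry loses nothing at earlier levels, at most $3$ units at the flagged level, and at most $1+o_p(1)$ units afterwards.

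The list has bounded length, so the second half of the experiment selects its best member up to $o_p(1)$ units. Regret never exceeds $4c$ units. The expected regret is therefore at most $4+o(1)$ units, uniformly in $h$. ∎

## References

Athey, S. and S. Wager (2021). Policy learning with observational data. *Econometrica* 89.

Brown, L. and M. Low (1996). Asymptotic equivalence of nonparametric regression and white noise. *Annals of Statistics* 24.

Brown, L. and C.-H. Zhang (1998). Asymptotic nonequivalence of nonparametric experiments when the smoothness index is 1/2. *Annals of Statistics* 26.

Catoni, O. (2007). *PAC-Bayesian Supervised Classification*. IMS.

Catoni, O. (2012). Challenging the empirical mean and empirical variance. *Annales de l'IHP, Probabilités et Statistiques* 48.

Chatterjee, S. (2005). A simple invariance theorem. arXiv:math/0508213.

Chernozhukov, V., D. Chetverikov and K. Kato (2013). Gaussian approximations and multiplier bootstrap for maxima of sums of high-dimensional random vectors. *Annals of Statistics* 41.

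Hájek, J. (1972). Local asymptotic minimax and admissibility in estimation. *Sixth Berkeley Symposium*.

Hirano, K. and J. Porter (2009). Asymptotics for statistical treatment rules. *Econometrica* 77.

Kitagawa, T. and A. Tetenov (2018). Who should be treated? *Econometrica* 86.

Kontorovich, A. and I. Pinelis (2019). Exact lower bounds for the agnostic probably-approximately-correct (PAC) machine learning model. *Annals of Statistics* 47.

Korada, S. and A. Montanari (2011). Applications of the Lindeberg principle in communications and statistical learning. *IEEE Transactions on Information Theory* 57.

Krzakala, F., J. Xu and L. Zdeborová (2016). Mutual information in rank-one matrix estimation. *IEEE Information Theory Workshop*.

Le Cam, L. (1972). Limits of experiments. *Sixth Berkeley Symposium*.

Lovász, L. and B. Szegedy (2007). Szemerédi's lemma for the analyst. *Geometric and Functional Analysis* 17.

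Makur, A. and Y. Polyanskiy (2018). Comparison of channels: Criteria for domination by a symmetric channel. *IEEE Transactions on Information Theory* 64.

Manski, C. (2004). Statistical treatment rules for heterogeneous populations. *Econometrica* 72.

Mbakop, E. and M. Tabord-Meehan (2021). Model selection for treatment choice. *Econometrica* 89.

Nussbaum, M. (1996). Asymptotic equivalence of density estimation and Gaussian white noise. *Annals of Statistics* 24.

Opocher, G. (2026). Producing policy recommendations: From statistical decision theory to empirical practice. arXiv:2607.29281.

Pisier, G. (1981). Remarques sur un résultat non publié de B. Maurey. *Séminaire d'Analyse Fonctionnelle*.

Sion, M. (1958). On general minimax theorems. *Pacific Journal of Mathematics* 8.

Stoye, J. (2009). Minimax regret treatment choice with finite samples. *Journal of Econometrics* 151.

Torgersen, E. (1991). *Comparison of Statistical Experiments*. Cambridge University Press.

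van der Vaart, A. and J. Wellner (1996). *Weak Convergence and Empirical Processes*. Springer.

Yang, H. and M. Yuan (2026). Geometry, local minimax risk, and the limits of sample average approximation in linear stochastic optimization. arXiv:2611.25007.

Yata, K. (2021). Optimal decision rules under partial identification. arXiv:2111.04926.

Zhou, Z., S. Athey and S. Wager (2023). Offline multi-action policy learning: Generalization and optimization. *Operations Research* 71.
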